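\documentclass[10pt]{amsart}
\usepackage{amssymb}
\newcommand{\D}{\mathbb{D}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\renewcommand{\S}{\mathbb{S}}
\newcommand{\OB}{\operatorname{OB}}

\newtheorem{proposition}{Proposition}
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}

\begin{document}

\title[An orderable algebraically overtwisted manifold]{On the existence of orderable algebraically overtwisted contact manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We construct a closed contact 5--manifold which is orderable, although it becomes overtwisted after a single Legendrian surgery. All its finite covers have vanishing contact homology and none of them is weakly fillable.
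\end{abstract}

\maketitle

\section{Introduction}\label{sec: intro}

A closed cooriented contact manifold is \textit{orderable}, in the sense of Eliashberg and Polterovich \cite{EP}, if it has no contractible loop of contactomorphisms generated by a positive Hamiltonian. The known examples suggest that this property is governed by holomorphic curves. Orderability holds if some Reeb flow has no contractible closed orbit \cite{AFM}, or if some Liouville filling has non--zero symplectic homology \cite{CCD}. It fails for the standard spheres of dimension at least three \cite{EKP} and, more generally, for boundaries of subcritical Weinstein domains \cite{HS}, where symplectic homology vanishes.

Much effort has gone into locating overtwisted manifolds in this picture. Casals, Presas and Sandon \cite{CPS} proved that a positive loop on an overtwisted 3--manifold cannot have a $\mathcal{C}^0$--small Hamiltonian. Casals and Presas \cite{CP} then found positive loops on some overtwisted manifolds, and Hedicke \cite{He} has recently found a non--orderable overtwisted sphere. From the point of view of holomorphic curves, the characteristic feature of an overtwisted manifold is that its contact homology algebra is zero. Manifolds with this feature are called \textit{algebraically overtwisted} \cite{BN}; see \cite{Av,ALZ} for further examples. It is natural to ask whether it forces the existence of a contractible positive loop. We show that it does not.

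\begin{theorem}\label{thm:main}
There exists a closed connected orderable contact 5--manifold $(M,\xi)$ such that $M$, and every finite cover of $M$, has the following properties:
\begin{itemize}
\item[a.] Legendrian surgery along a suitable link of spheres makes it overtwisted. For $M$ itself one sphere suffices.
\item[b.] Its contact homology vanishes.
\item[c.] It has no weak symplectic filling.
\end{itemize}
\end{theorem}

Thus a contact manifold can be orderable even though the usual sources of orderability, namely a filling, an augmentation of contact homology or a hypertight contact form, are missing on all its closed covers. To our knowledge no orderable manifold with vanishing contact homology was previously known. By Property a., non--orderability cannot be deduced from any condition that holds for overtwisted manifolds and passes from the convex to the concave end of a Weinstein cobordism.

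The limits of the result should be stated. Theorem \ref{thm:main} does not decide whether every overtwisted manifold is non--orderable: the manifold $M$ is tight. It concerns contractible loops only, and our construction is specific to dimension five.

Orderability has the following quantitative consequence. It contrasts with the subcritical case, where the contact Hofer norm of a Reeb flow grows more slowly than time \cite{HS}, and with the uniform energy bounds for Legendrian isotopies in the complement of an overtwisted disc \cite{dPN}.

\begin{corollary}\label{cor:hofer}
Let $\alpha$ be any contact form on $(M,\xi)$, with Reeb flow $R_t$, and let $T>0$. If a contact Hamiltonian $H_\theta$, $\theta\in[0,1]$, generates a path $\{\psi_\theta\}$ homotopic with fixed endpoints to $\{R_{T\theta}\}$, then
$$\int_0^1\|H_\theta\|_{\mathcal{C}^0}\,d\theta\geq T.$$
\end{corollary}

The deduction is the one in \cite{HS}. If the inequality fails, pick a smooth function $A$ with $A(0)=0$, $A(1)=T$ and $\dot A(\theta)>\|H_\theta\|_{\mathcal{C}^0}$. Then $\{R_{-A(\theta)}\circ\psi_\theta\}$ is a contractible closed path with negative Hamiltonian. Reversing and reparametrizing it gives a non--constant non--negative contractible loop, which contradicts orderability by \cite[Proposition 2.1.B]{EP}.

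Three ideas enter the proof of Theorem \ref{thm:main}. The first is Seidel's observation \cite{Se} that the square of a four--dimensional Dehn twist becomes symplectically trivial once the vanishing sphere $S$ is given a small non--zero area. Murphy and Siegel \cite{MuS} used this to construct subflexible Weinstein domains. We use it to fill weakly an open book with a left--handed monodromy, of the kind studied by Chiang, Ding and van Koert \cite{CDK}. The second idea is a surgery that makes $S$ a torsion class in every finite cover, which destroys these fillings. Its lifts to a certain infinite cover can still be given non--zero areas, with alternating signs. The third is that a contractible positive loop displaces a stabilized Lagrangian torus, as in \cite{EP}, and that this displacement only involves a compact part of the infinite cover. Such a part embeds in a weakly fillable manifold, where Gromov's method \cite{Gr} rules the displacement out.

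Section \ref{sec: prelim} collects the facts that we need on weak fillings and surgery, and Section \ref{sec: open book} constructs the weak fillings of the open book. In Section \ref{sec: proof} we define $M$ and prove Theorem \ref{thm:main}, postponing to Section \ref{sec: tori} the proof of a non--displaceability statement.

\section{Preliminaries on weak fillings and contact surgery}\label{sec: prelim}

All contact structures are cooriented. We use the notion of weak filling of Massot, Niederkr\"uger and Wendl \cite{MNW}.

\begin{definition}
A compact symplectic 6--manifold $(W,\omega)$ is a \emph{weak filling} of $(V,\ker\alpha)$ if $\partial W=V$ as oriented manifolds and
$$\alpha\wedge(\omega|_V+s\,d\alpha)^2>0\quad\mbox{for all }s\geq0.$$
\end{definition}

The condition does not depend on the contact form $\alpha$. We allow $W$ and $V$ to be disconnected. The next two lemmas are standard, see \cite[Section 2]{MNW}.

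\begin{lemma}\label{lem:end}
Let $(W,\omega)$ be a weak filling of $(V,\ker\alpha)$ and let $\eta$ be a closed 2--form on $V$ cohomologous to $\omega|_V$. Then $\omega$ extends to a symplectic form on $\widehat W=W\cup([0,\infty)\times V)$ which equals $\eta+d(t\alpha)$ on $[t_0,\infty)\times V$, for some $t_0>0$.
\end{lemma}

\begin{proof}
In a suitable collar $\omega=\omega|_V+d(t\alpha)$, and by definition this form is symplectic for all $t\geq0$. Write $\eta=\omega|_V+d\gamma$ and add $d(\kappa(t)\gamma)$, where $\kappa$ increases from $0$ to $1$. The sum is symplectic if $\dot\kappa$ is small and supported where $t$ is large.
\end{proof}

\begin{lemma}\label{lem:surgery}
Let $(W,\omega)$ be a weak filling of $V$. Let $V'$ be obtained from $V$ either by a contact connected sum, or by Legendrian surgery along a sphere $\Sigma$ with $\int_\Sigma\omega=0$. Then $\omega$ extends over a collar and the corresponding handle to a weak filling $W'$ of $V'$. If $c_1(W)=0$ then $c_1(W')=0$.
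\end{lemma}

\begin{proof}
The form $\omega|_V$ is exact near the attaching sphere, so we can apply Lemma \ref{lem:end} with a form $\eta$ vanishing there. Truncate $\widehat W$ at a large value of $t$. The boundary is still weak, and it is convex near the attaching sphere, so a Weinstein handle \cite{We} can be attached. The new part of the boundary is convex and the rest is unchanged. The handle has index $1$ or $3$, hence $H^2(W';\Z)\to H^2(W;\Z)$ is injective.
\end{proof}

Let $\tau$ be the right--handed Dehn twist of $T^*\S^2$ and let $\OB(\tau^j)$ be the contact open book with page $\D T^*\S^2$ and monodromy $\tau^j$. It is a simply connected 5--manifold. The zero section of a page is a Legendrian sphere, and Legendrian surgery along it turns $\OB(\tau^j)$ into $\OB(\tau^{j+1})$, see \cite{vK}. Overtwistedness is meant in the sense of \cite{BEM}. We shall quote the following results.

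\begin{theorem}\label{thm:ot}
The following statements hold for closed contact 5--manifolds.
\begin{itemize}
\item[a.] $\OB(\tau^{-1})$ is overtwisted \cite{CMP}.
\item[b.] A loose Legendrian in a connected overtwisted manifold has overtwisted complement \cite{BEM,Mu}.
\item[c.] An overtwisted manifold has no weak filling \cite{BEM,MNW}.
\item[d.] The contact homology of an overtwisted manifold vanishes \cite{BvK,CMP}. An exact symplectic cobordism induces a unital algebra map from the contact homology of its convex end to that of its concave end \cite{Pa}.
\end{itemize}
\end{theorem}

Part c. is the obstruction to weak fillings given by a plastikstufe contained in a ball. Its semipositivity hypothesis is automatic for 6--dimensional fillings.

\section{Weak fillings of a left--handed open book}\label{sec: open book}

From now on $N=\OB(\tau^{-2})$, and $S\subset N$ is the oriented zero section of a page.

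\begin{proposition}\label{prop:fill}
For every sufficiently small $\varepsilon\neq0$, of either sign, $N$ has a weak filling $(W_\varepsilon,\Omega_\varepsilon)$ with $c_1(W_\varepsilon)=0$ and $\int_S\Omega_\varepsilon=4\pi\varepsilon$.
\end{proposition}

\begin{proof}
We start from the model in \cite{Se}. Write
$$T^*\S^2=\{(u,v)\in\R^3\times\R^3:\ |u|=1,\ u\cdot v=0\},\qquad\lambda=v\cdot du,$$
and set $\omega_\varepsilon=d\lambda+\varepsilon\beta$, where $\beta$ is the pull--back of the area form of $\S^2$ and $|\varepsilon|<1/2$. The rotation action of $SO(3)$ is Hamiltonian for $\omega_\varepsilon$, and its moment map has norm
$$\rho_\varepsilon=\sqrt{|v|^2+\varepsilon^2}.$$
Wherever the norm of an $SO(3)$ moment map is non--zero, it generates a $2\pi$--periodic flow. Denote by $\sigma^\varepsilon_t$ the flow of the vector field $X$ with $\iota_X\omega_\varepsilon=-d\rho_\varepsilon$. It preserves $|v|$, it is defined everywhere if $\varepsilon\neq0$, and on $\{v\neq0\}$ it depends smoothly on $\varepsilon$, including at $\varepsilon=0$.

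Fix $k\in\{1,-1\}$ and a smooth function $g$ with $g(\rho)=k\rho$ for $\rho\leq1$ and $g(\rho)=0$ for $\rho\geq2$. The time--dependent rotation $\sigma^0_{-2\pi g'(|v|)}$ is the identity for $|v|\leq1$ and for $|v|\geq2$. By the definition of the Dehn twist, it represents $\tau^2$ for one value of $k$ and $\tau^{-2}$ for the other. We choose the second value.

Let $(r,\theta)$ be polar coordinates on $\R^2$, with $\theta\in\R/2\pi\Z$. Let $b:[0,4]\to[0,1]$ be non--increasing, with $b=1$ on $[0,3]$, $b>0$ on $[0,4)$, $b(4)=0$ and $b'(4)<0$. Let $\chi(r)$ vanish near $0$ and equal $1$ for $r\geq1/2$. For $\varepsilon\neq0$ define
$$W_\varepsilon=W=\{|v|\leq4,\ r^2\leq b(|v|)\}\subset T^*\S^2\times\R^2,$$
$$\Omega_\varepsilon=\omega_\varepsilon+d\Big(\big(Cr^2+\chi(r)g(\rho_\varepsilon)\big)d\theta\Big).$$
We have
$$\Omega_\varepsilon^3=3\,\big(2Cr+\chi'(r)g(\rho_\varepsilon)\big)\,\omega_\varepsilon^2\wedge dr\wedge d\theta.$$
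Therefore $\Omega_\varepsilon$ is symplectic for a large constant $C$, and $C$ can be chosen independently of $\varepsilon$. Scaling $g$ and then $\varepsilon$ to zero deforms $\Omega_\varepsilon$ through symplectic forms to a product form. Hence $c_1(W_\varepsilon)=0$.

The form $\Omega_0$ is singular along $\{v=0\}$. To take the limit $\varepsilon\to0$ on the boundary we first change coordinates. On $\partial W\cap\{|v|<1/2\}=\{|v|<1/2\}\times\S^1$ the map
$$\Phi_\varepsilon(x,\theta)=\big(\sigma^\varepsilon_{k\theta}(x),\theta\big)$$
satisfies $\Phi_\varepsilon^*\omega_\varepsilon=\omega_\varepsilon+k\,d\rho_\varepsilon\wedge d\theta=\Omega_\varepsilon|_{\partial W}$. Let
$$V_\varepsilon=\big(\partial W\cap\{|v|>1/4\}\big)\cup_{\Phi_\varepsilon}\big(\{|v|<1/2\}\times\S^1\big),$$
glued over $1/4<|v|<1/2$. Give it the closed 2--form $\eta_\varepsilon$ which is $\Omega_\varepsilon$ on the first piece and $\omega_\varepsilon$ on the second. Then $(V_\varepsilon,\eta_\varepsilon)$ is a smooth family for all $|\varepsilon|<1/2$. For $\varepsilon\neq0$ the map $\Phi_\varepsilon$ extends over $\{v=0\}$, so that
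$$(V_\varepsilon,\eta_\varepsilon)\cong(\partial W,\Omega_\varepsilon|_{\partial W}).$$

Consider now $\varepsilon=0$. Since $\Phi_0^*\lambda=\lambda+k|v|\,d\theta$, we have $\eta_0=d\alpha$, where
$$\alpha=\lambda+\big(Cr^2+g(|v|)\big)d\theta\ \mbox{ on the first piece},\qquad\alpha=\lambda+C\,d\theta\ \mbox{ on the second}.$$
This is a contact form. On the second piece this is clear. On $\{|v|>2\}$ it is induced by the Liouville field $v\partial_v+\frac r2\partial_r$, which points out of $W$; in particular the contact orientation is the boundary orientation. On $\{1/4<|v|\leq3\}$ the contact condition is $C+g-|v|g'>0$, which holds for $C$ large. The form $\alpha$ is adapted to the open book with binding $\{r=0\}$ and fibration $\theta$. On the page $\{|v|\leq3\}$ the return map of its Reeb flow is $\sigma^0_{-2\pi g'(|v|)}$, and on $\{|v|\geq3\}$ it is the standard model for a neighborhood of the binding. Thus $(V_0,\ker\alpha)=N$, with $S=\{v=0,\ \theta=0\}$ in the second piece.

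Finally, trivialize the family $V_\varepsilon$. Then $\eta_\varepsilon\to d\alpha$ uniformly as $\varepsilon\to0$. Since
$$\eta_\varepsilon+s\,d\alpha=(1+s)\Big(d\alpha+\frac{\eta_\varepsilon-d\alpha}{1+s}\Big),$$
for small $|\varepsilon|$ we get $\alpha\wedge(\eta_\varepsilon+s\,d\alpha)^2>0$ for all $s\geq0$. Moreover $\int_S\eta_\varepsilon=\varepsilon\int_{\S^2}\beta=4\pi\varepsilon$.
\end{proof}

In particular $[S]\neq0$ in $H_2(N;\Q)$.

\section{Proof of Theorem \ref{thm:main}}\label{sec: proof}

We begin by defining $M$. Consider Higman's group \cite{Hi}
$$\Gamma=\big\langle a_i,\ i\in\Z/4\ \big|\ a_i^{-1}a_{i+1}a_i=a_{i+1}^2\big\rangle.$$
It has no proper subgroup of finite index, and the element $w=a_0$ has infinite order. Let $Q$ be a 6--dimensional Weinstein domain with one 0--handle, four 1--handles and four 2--handles attached according to this presentation, and let $Z=\partial Q$. Then $\pi_1(Z)=\pi_1(Q)=\Gamma$. The abelianized relations form a unimodular matrix, so $H^2(Q;\Z)=0$ and $c_1(Q)=0$.

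In the contact connected sum $N\#Z$, whose fundamental group is $\Gamma$, consider the class
$$[S]+w\cdot[S]\in\pi_2(N\#Z).$$
Represent it by a sphere disjoint from $S$, which is possible by general position. The first Chern class of the contact structure vanishes on this sphere, because it vanishes on the Legendrian sphere $S$. By the $h$--principle for Legendrian immersions \cite{EM} the sphere can be approximated by a Legendrian immersion, which is generically an embedding. After a stabilization we obtain a Legendrian sphere $\Lambda$ in this class which is disjoint from $S$ and loose in the complement of $S$ \cite{Mu}.

Let $Y=\S T^*\T^3=\T^3\times\S^2$. It is filled by $\D T^*\T^3$, and its contact form $p\cdot dq$ restricts to a closed form on the torus $L=\T^3\times\{p_0\}$. We define
$$M=(N\#Z)_\Lambda\ \#\ Y,$$
where the subscript denotes Legendrian surgery. The last connected sum is made at a ball in $Z$ away from $\Lambda$ and at a ball in $Y$ away from $L$. Thus $S$ and $L$ lie in $M$, and $\pi_1(M)=\Gamma*\Z^3$.

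\begin{proposition}\label{prop:abc}
Every finite cover $M'$ of $M$ satisfies Properties a., b. and c. of Theorem \ref{thm:main}.
\end{proposition}

\begin{proof}
Surgery along $S$ turns $N\#Z$ into $\OB(\tau^{-1})\#Z$. This manifold is overtwisted, and $\Lambda$ is loose in it. By Theorem \ref{thm:ot}.b there is an overtwisted disc disjoint from $\Lambda$, and it survives the surgery along $\Lambda$. Hence the manifold $M_S$, obtained from $M$ by surgery along $S$, is overtwisted. Surgery on $M'$ along all the lifts of $S$ gives a finite cover of $M_S$, which is also overtwisted. This proves Property a. Property b. follows by applying Theorem \ref{thm:ot}.d to the surgery cobordism.

For Property c. we first check that $S$ is a torsion class in $(N\#Z)_\Lambda$. In $H_2(N\#Z;\Q)$ we have $[\Lambda]=2[S]\neq0$. By Poincar\'e duality some 3--cycle has non--zero intersection number with $\Lambda$. Therefore the meridian 2--sphere of $\Lambda$ is torsion in the complement of $\Lambda$, and the inclusion of this complement in $N\#Z$ is an isomorphism on $H_2(\,\cdot\,;\Q)$. So in the complement $2S$ is rationally homologous to a push--off of $\Lambda$, and this push--off bounds a 3--disc after the surgery.

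The summand $(N\#Z)_\Lambda\setminus\{\mathrm{ball}\}$ of $M$ has fundamental group $\Gamma$, so any finite cover of $M$ is trivial over it. Consequently every lift of $S$ to $M'$ is a torsion class. If $M'$ had a weak filling, the symplectic form would integrate to zero over all these lifts. Lemma \ref{lem:surgery} would then provide a weak filling of an overtwisted manifold, contradicting Theorem \ref{thm:ot}.c.
\end{proof}

It remains to show that $M$ is orderable. Let $\widetilde M\to M$ be the regular cover associated with the projection $\Gamma*\Z^3\to\Gamma$. It can be described as follows. Start from the boundary $\widetilde Z$ of the universal cover $\widetilde Q$ of $Q$. For each $g\in\Gamma$, form the connected sum with a copy $N_g$ of $N$ and a copy $Y_g$ of $Y$. Then perform Legendrian surgery along the lifts $\Lambda_g$ of $\Lambda$. Before this last step $\Lambda_g$ is homologous to $S_g+S_{gw}$, where $S_g\subset N_g$ is the lift of $S$. We identify $L$ with its copy in $Y_1$.

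\begin{proposition}\label{prop:compact}
Let $B\subset\widetilde M$ be a compact set containing $L$. Then a neighborhood of $B$ has a contact embedding into a closed contact 5--manifold $V$ with a weak filling $(W,\omega)$ such that $c_1(W)=0$, the form $\omega$ is exact near $L$, and $\pi_1(L)\to\pi_1(W)$ is injective.
\end{proposition}

\begin{proof}
Fix $\varepsilon>0$ small enough for Proposition \ref{prop:fill}. Since $w$ has infinite order, alternating signs along each coset $g\langle w\rangle$ gives numbers $\varepsilon_g\in\{\varepsilon,-\varepsilon\}$ with
$$\varepsilon_g+\varepsilon_{gw}=0\quad\mbox{for all }g\in\Gamma.$$

A compact neighborhood of $B$ meets the regions glued in by the surgeries along $\Lambda_g$ only for $g$ in a finite set $F_0$. For each $g\in F_0$ choose a 3--chain with boundary $\Lambda_g-S_g-S_{gw}$. Let $B_0$ be the union of these chains, of the surgery neighborhoods of the spheres $\Lambda_g$ with $g\in F_0$, and of the part of the neighborhood of $B$ outside the glued--in regions. It is a relatively compact subset of the manifold obtained from $\widetilde Z$ by the connected sums.

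The handles of $Q$ lift to a locally finite Weinstein handle decomposition of $\widetilde Q$. Take a finite subhandlebody $Q_0\subset\widetilde Q$ and a finite set $F\subset\Gamma$, both large enough that $B_0$ is contained, with the same contact structure, in
$$V'=\partial Q_0\ \#\ \big(\#_{g\in F}\,(N_g\#Y_g)\big).$$
Let $V$ be the result of Legendrian surgery on $V'$ along the $\Lambda_g$ with $g\in F_0$. It contains a neighborhood of $B$.

Fill $\partial Q_0$ by $Q_0$, each $Y_g$ by $\D T^*\T^3$, and each $N_g$ by $W_{\varepsilon_g}$. All these fillings have $c_1=0$. By Lemma \ref{lem:surgery} their boundary connected sum is a weak filling of $V'$, and for $g\in F_0$
$$\int_{\Lambda_g}\omega=\int_{S_g}\omega+\int_{S_{gw}}\omega=4\pi(\varepsilon_g+\varepsilon_{gw})=0.$$
Applying Lemma \ref{lem:surgery} again we obtain a weak filling $(W,\omega)$ of $V$ with $c_1(W)=0$. The copy of $\D T^*\T^3$ that fills $Y_1$ is a boundary connected summand of $W$ on which $\omega$ is exact. This gives the two assertions about $L$.
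\end{proof}

Together with Theorem \ref{thm:ot}.c, Proposition \ref{prop:compact} already shows that $M$ is tight. For orderability we need the following result, which is proved in Section \ref{sec: tori}. We write $\S^1\subset T^*\S^1$ for the zero section.

\begin{proposition}\label{prop:nondisp}
Let $\widehat W$ be a completion, as in Lemma \ref{lem:end}, of a 6--dimensional weak filling with $c_1=0$. Let $L'\subset\widehat W$ be a Lagrangian torus such that $\pi_1(L')\to\pi_1(\widehat W)$ is injective. Then no compactly supported Hamiltonian isotopy of $\widehat W\times T^*\S^1$ displaces $L'\times\S^1$.
\end{proposition}

Suppose now that $M$ has a contractible positive loop. There is then a smooth family of based loops $\{\phi_{s,\theta}\}_{\theta\in\S^1}$, $s\in[0,1]$, which is constant for $s=0$ and positive for $s=1$. Each of them lifts to a path of contactomorphisms of $\widetilde M$ starting at the identity. The endpoint of this path is a deck transformation depending continuously on $s$, hence it is the identity. So the whole family lifts to a family of loops on $\widetilde M$.

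Let $\alpha$ be the lift of a contact form on $M$ that equals $p\cdot dq$ near $L$. Let $F_{s,\theta}$ be the induced transformations of the symplectization $\big((0,\infty)\times\widetilde M,t\alpha\big)$. They preserve $t\alpha$, and for fixed $s$ they are generated by the Hamiltonian $H_{s,\theta}=t\,h_{s,\theta}$, where $h_{s,\theta}$ is the contact Hamiltonian of the loop. Use coordinates $(y,\theta)$ on $T^*\S^1$ and consider the suspensions
$$\Psi_s(x,y,\theta)=\Big(F_{s,\theta}(x),\ y-H_{s,\theta}\big(F_{s,\theta}(x)\big),\ \theta\Big).$$
The pull--back of $t\alpha$ under $(x,\theta)\mapsto F_{s,\theta}(x)$ is $t\alpha+(H_{s,\theta}\circ F_{s,\theta})\,d\theta$. Hence $\Psi_s$ preserves the Liouville form $t\alpha+y\,d\theta$, and $\{\Psi_s\}$ is a Hamiltonian isotopy starting at the identity. Since $H_{1,\theta}>0$, the map $\Psi_1$ sends the compact set
$$A=\{1\}\times L\times\S^1\subset\{y=0\}$$
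into $\{y<0\}$. Cutting off away from the trace of $A$, we obtain a compactly supported Hamiltonian $G_s$ on $(0,\infty)\times\widetilde M\times T^*\S^1$ whose flow displaces $A$.

Let $B\subset\widetilde M$ be a compact set containing $L$ and the projection of the support of $G$, and take $V$ and $W$ from Proposition \ref{prop:compact}. Extend $\alpha$ from a neighborhood of $B$ to a contact form on $V$. Choose a closed 2--form $\eta$ on $V$ which is cohomologous to $\omega|_V$ and vanishes near $L$, and form the completion $\widehat W$ of Lemma \ref{lem:end}. For $c>t_0$ the torus $L_c=\{c\}\times L\subset\widehat W$ is Lagrangian, because both $\eta$ and $d\alpha$ vanish on $L$. Its fundamental group injects in $\pi_1(\widehat W)$.

The dilation $m_c(t,x,y,\theta)=(ct,x,cy,\theta)$ takes $A$ to $L_c\times\S^1$. For large $c$ it takes the support of $G$ into $\{t>t_0\}$, and
$$c^{-1}m_c^*\big(\eta+d(t\alpha)+dy\wedge d\theta\big)=c^{-1}\eta+d(t\alpha)+dy\wedge d\theta.$$
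As $c\to\infty$ these forms converge smoothly, on the support of $G$, to $d(t\alpha)+dy\wedge d\theta$. The corresponding Hamiltonian flows of $G$ converge too, so they displace $A$ for large $c$. This means that the compactly supported Hamiltonian $c\,G_s\circ m_c^{-1}$ on $\widehat W\times T^*\S^1$ displaces $L_c\times\S^1$, in contradiction with Proposition \ref{prop:nondisp}. Hence $M$ is orderable, and Theorem \ref{thm:main} follows from Proposition \ref{prop:abc}.

\section{Incompressible Lagrangian tori in weak fillings}\label{sec: tori}

This section contains the proof of Proposition \ref{prop:nondisp}. It follows Gromov's argument \cite{Gr}, in the quantitative form of \cite{Oh}. We cannot simply quote an estimate for the displacement energy, since $\widehat W$ contains spheres of small symplectic area. Bubbling of discs will be excluded by a choice of almost complex structure, and bubbling of spheres by a dimension count. We refer to \cite{MS} for the standard transversality and compactness results.

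Write $X=\widehat W\times T^*\S^1$ and $T=L'\times\S^1$. Suppose that the flow of a compactly supported Hamiltonian $G_\sigma$, $\sigma\in[0,1]$, displaces $T$, and set
$$E=1+\int_0^1(\max G_\sigma-\min G_\sigma)\,d\sigma.$$

\begin{lemma}\label{lem:J}
There is a tame almost complex structure $J$ on $X$ with the following properties:
\begin{itemize}
\item[a.] The functions $t$ and $|y|$ satisfy the maximum principle on $J$--holomorphic curves in the regions where they are large.
\item[b.] Every non--constant $J$--holomorphic disc with boundary on $T$, and every non--constant $J$--holomorphic sphere meeting $T$, has area greater than $E$.
\item[c.] All non--constant $J$--holomorphic spheres lie in a countable union $\mathcal{Z}$ of smooth images of 4--manifolds.
\end{itemize}
\end{lemma}

\begin{proof}
We take a product structure $J=J_W\oplus j$. Identify a closed neighborhood $U$ of $L'$ with $\{(q,p)\in\T^3\times\R^3:|p|\leq\delta\}$, so that $\omega=\sum dq_l\wedge dp_l$. For a large constant $\kappa$, let $J_W$ be the structure on $U$ for which the functions $z_l=q_l+i\kappa p_l$ are holomorphic. Let $j$ be the structure on $T^*\S^1$ for which $z_4=\theta-i\kappa y$ is holomorphic. In these coordinates the symplectic form is $\kappa^{-1}$ times the Euclidean one.

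On a region $\{t\geq t_1\}$ disjoint from $U$ let $J_W$ be cylindrical: it sends $t\partial_t$ to the Reeb field of $\alpha$ and restricts to a fixed $d\alpha$--compatible structure on $\ker\alpha$. It is compatible with $d(t\alpha)$, and in the associated metric $\eta$ has norm $O(1/t)$. So it is tamed by $\omega$ if $t_1$ is large. The function $t$ is plurisubharmonic there, and $y$ is harmonic on $j$--holomorphic curves. This gives Property a.

Since $\pi_1(T)$ injects in $\pi_1(X)$, each lift of $T$ to the universal cover of $X$ is a copy of $\R^4$, and it has a neighborhood identified by $z$ with $\{|\mathrm{Im}\,z|<\kappa\delta\}\subset\C^4$. This neighborhood contains the ball of radius $\kappa\delta$ about any real point. A non--constant disc or sphere as in b. lifts to the universal cover, where it passes through the center of such a ball and is proper in it, with real boundary in the case of a disc. By Schwarz reflection and Lelong's inequality its Euclidean area in the ball is at least $\pi\kappa^2\delta^2/2$. Its symplectic area is thus at least $\pi\kappa\delta^2/2$, which exceeds $E$ for $\kappa$ large. This gives Property b.

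No non--constant sphere is contained in $U$ or in $\{t\geq t_1\}$, because on these sets $J_W$ is tamed by an exact form. Therefore, for a generic tame extension of $J_W$ to the rest of $\widehat W$, all simple spheres are regular. As $\dim\widehat W=6$ and $c_1=0$, they are isolated up to reparametrization, and there are countably many. Any holomorphic sphere in $X$ is constant in the factor $T^*\S^1$. We can then take for $\mathcal{Z}$ the product of the union of the simple spheres with $T^*\S^1$.
\end{proof}

We can now prove Proposition \ref{prop:nondisp}. Choose a smooth family of compactly supported functions $\beta_R:\R\to[0,1]$, $R\geq0$, monotone on each half--line, with $\beta_0=0$ and with $\beta_R=1$ on $[-R,R]$ for $R\geq1$. Fix $x_0\in T$ and consider the finite energy maps $u:\R\times[0,1]\to X$ such that
\begin{equation}\label{eq:floer}
\partial_su+J\big(\partial_\sigma u-\beta_R(s)X_{G_\sigma}(u)\big)=0,\qquad u(\R\times\{0,1\})\subset T,\qquad u(0,0)=x_0.
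\end{equation}
By removal of singularities each of them extends to a disc. For $a\in\pi_2(X,T)$ let $\mathcal{M}(a)$ be the space of pairs $(R,u)$ with $u$ a solution in the class $a$. Since $\pi_1(T)$ injects, every such class comes from a sphere, and so it has Maslov index $0$. Hence each $\mathcal{M}(a)$ has expected dimension $4-4+1=1$.

Solutions in the class $a=0$ have energy at most $E-1$. By Lemma \ref{lem:J}.a all solutions stay in a fixed compact set. For $R=0$ the only element of $\mathcal{M}(0)$ is the constant map, which is regular. For small $R$ the energy in the class $0$ is too small for bubbling, so near $R=0$ the space $\mathcal{M}(0)$ is a half--open interval. For $R$ at least some $R_1$ there are no solutions of energy at most $E$ in any class. Indeed, such a solution satisfies
$$\int_0^1|\partial_\sigma u-X_{G_\sigma}(u)|^2\,d\sigma\leq\frac{E}{2R}$$
for some $s\in[-R,R]$. A sequence of them with $R\to\infty$ would produce a Hamiltonian chord of $G$ from $T$ to $T$, and there is none.

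Add to (\ref{eq:floer}) a small generic Hamiltonian perturbation, depending on $R$ and on the point of the strip. We take it with compact support in $X$ and in the interior of the strip, and equal to zero for $R$ near $0$ and for $R\geq R_1$. The energy in the class $0$ remains less than $E$. In the perturbed range of $R$, the spaces $\mathcal{M}(a)$ become 1--manifolds and the evaluation maps
$$\mathcal{M}(a)\times\big(\R\times(0,1)\big)\longrightarrow X,\qquad(R,u,\zeta)\longmapsto u(\zeta),$$
become transverse to the maps that parametrize $\mathcal{Z}$. Their domains have dimension $3$ and $3+4<\dim X=8$, so they miss $\mathcal{Z}$.

We claim that $\mathcal{M}(0)$ is compact. By Gromov compactness, any sequence in it has a subsequence converging to a solution $(R,u)$ with $R<R_1$, together with bubbles of area at most $E$. By Lemma \ref{lem:J}.b no bubble is a disc or a sphere meeting $T$. In particular the constraint $u(0,0)=x_0$ holds in the limit, and $(R,u)\in\mathcal{M}(a)$ for some $a$. If there were a bubble, then $R$ would lie in the perturbed range and $u$ would meet a non--constant holomorphic sphere at an interior point. This is impossible, because $u$ misses $\mathcal{Z}$.

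Thus $\mathcal{M}(0)$ is a compact 1--manifold whose boundary consists of exactly one point, the constant solution at $R=0$. This contradiction proves Proposition \ref{prop:nondisp} and completes the proof of Theorem \ref{thm:main}.

\end{document}
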